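\documentclass{amsart}

\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\scA}{\mathscr{A}}
\newcommand{\scG}{\mathscr{G}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\tbra}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Energy-to-Strichartz estimate on bounded domains]{The energy-to-Strichartz estimate on bounded domains and the global dynamics of the energy critical damped wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

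\begin{abstract}
The defocusing quintic wave equation on a smooth bounded domain $\Omega\subset\R^3$ is globally well-posed by a theorem of Burq, Lebeau, and Planchon. Whether the Strichartz norm of the solution is bounded in terms of its energy has remained open. We prove such a bound on every smooth bounded domain with the Dirichlet condition. It holds for all energies in the defocusing case, and in the sharp range below the ground state in the focusing case. We give two applications to the damped equation. Solutions of the focusing equation which start in the potential well are global and decay exponentially. The defocusing equation with a time dependent force has a compact uniform attractor, which is bounded in $H^2\times H^1$ if the force is regular in time.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $\Omega\subset\R^3$ be a bounded domain with $C^\infty$ boundary and let $\gamma\geq0$. Our starting point is the linear damped wave equation
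\begin{align}
\label{DW}
\partial_t^2w-\Delta w+\gamma\partial_tw=h,\qquad w|_{\partial\Omega}=0.
\end{align}
All functions in this paper are real valued. We write $\vec w=(w,\partial_tw)$, and $\cH=H_0^1(\Omega)\times L^2(\Omega)$ is the energy space.

On $\R^d$, Inui \cite{Inu19} proved Strichartz estimates for the damped wave equation by splitting the solution in frequency. The low frequencies obey the estimates of the heat equation, while the high frequencies obey those of the wave equation with an exponentially decaying factor. He deduced that, for the energy critical nonlinear equation, both global existence and decay follow from the finiteness of one space-time norm. On a bounded domain, Strichartz estimates for \eqref{DW} are due to Burq, Lebeau, and Planchon \cite{BLP08} and to Blair, Smith, and Sogge \cite{BSS09}. Our aim is to bound the corresponding space-time norm for large solutions of
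\begin{align}
\label{NLDW}
\tag{NLDW}
\left\{
\begin{array}{ll}
\partial_t^2u-\Delta u+\gamma\partial_tu+f(u)=g, & (t,x)\in I\times\Omega,\\
u=0, & (t,x)\in I\times\partial\Omega,
\end{array}
\right.
\end{align}
where $f(u)$ behaves like $u^5$ (the defocusing case) or $-u^5$ (the focusing case).

In the defocusing case, global well-posedness was proved in \cite{BLP08}, following the work of Shatah and Struwe \cite{ShSt94} on $\R^3$. The proof excludes concentration for each individual solution. It does not give the \emph{energy-to-Strichartz estimate}
\begin{align}
\label{ETS}
\norm{u}_{L^4(t,t+1;L^{12}(\Omega))}\leq \Theta\left(\norm{\vec u(t)}_{\cH}+\norm{g}_{L^1(t,t+1;L^2(\Omega))}\right)
\end{align}
with an increasing function $\Theta$. Kalantarov, Savostianov, and Zelik \cite[Sections 1 and 3]{KSZ16} identified the lack of such a bound as the main obstacle in the long time theory. For autonomous equations they avoided it by using the finiteness of the dissipation integral, which is not available when $g$ depends on $t$. The non-autonomous theory has therefore been developed on the torus \cite{SaZe20}, and \eqref{ETS} on bounded domains is left as an open problem in \cite{SaZe20,Zel23}. For recent work on bounded domains with Kelvin--Voigt damping or with subquintic nonlinearities, see \cite{CaCa26,LLN26}.

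Uniform space-time bounds for the defocusing equation are known on $\R^3$ (Bahouri and G\'erard \cite{BaGe99}, see also Tao \cite{Tao06}), outside a strictly convex obstacle (Gallagher and G\'erard \cite{GaGe01}), and on compact manifolds without boundary (Laurent \cite{Lau11}). Lafontaine and Laurent \cite{LaLa26} treat further exterior domains under hypotheses on the rays. The difficulty in a general bounded domain is that a concentrated wave may be reflected many times in a short interval and may focus again.

In the focusing case, even global existence is at issue. The potential well method of Sattinger \cite{Sat68} and Payne and Sattinger \cite{PaSa75} bounds the energy norm. At the critical exponent, this bound does not allow one to continue the solution. On $\R^3$, Kenig and Merle \cite{KeMe08} proved that the solutions in the potential well are global. To our knowledge, the same statement on bounded domains has been open, since concentration at a boundary point had not been excluded.

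We settle both problems by one argument, with no geometric assumption on $\Omega$.

\subsection{Main results}

For an interval $I$, we set
\begin{align*}
S(I):=L^5(I;L^{10}(\Omega)),\qquad X(I):=L^4(I;L^{12}(\Omega)).
\end{align*}
We always assume that $f\in C^1(\R)$, $|f'(s)|\lesssim1+s^4$, and $g\in L^1_{\mathrm{loc}}(I;L^2)$.

\begin{definition}[solution]
A function $u$ is a solution to \eqref{NLDW} on $I$ if $\vec u\in C(I;\cH)$, $u\in S(J)$ for every compact $J\subset I$, and the equation holds in the sense of distributions.
\end{definition}

The main estimate concerns the Dirichlet problem for
\begin{align}
\label{NLW}
\partial_t^2u-\Delta u+\iota u^5=h,\qquad \iota\in\{1,-1\}.
\end{align}
The damping and the force will be placed in $h$. For $\vec\varphi=(\varphi_0,\varphi_1)$, we set
\begin{align*}
\norm{\vec\varphi}_{\cH}^2:=\norm{\nabla\varphi_0}_{L^2}^2+\norm{\varphi_1}_{L^2}^2,
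\qquad
E(\vec\varphi):=\frac12\norm{\vec\varphi}_{\cH}^2+\frac\iota6\norm{\varphi_0}_{L^6}^6.
\end{align*}
Let $W(x)=(1+|x|^2/3)^{-1/2}$ be the ground state on $\R^3$. We define
\begin{align*}
\mu:=\infty\quad\text{if }\iota=1,\qquad
\mu:=E(W,0)=\frac13\norm{\nabla W}_{L^2(\R^3)}^2\quad\text{if }\iota=-1,
\end{align*}
and, for $E_0<\mu$,
\begin{align*}
\scG(E_0):=\left\{\vec\varphi\in\cH:E(\vec\varphi)\leq E_0,\ \norm{\nabla\varphi_0}_{L^2}^2<3\mu\right\}.
\end{align*}
In the defocusing case, this is the set of all data with energy at most $E_0$.

\begin{theorem}[energy-to-Strichartz estimate]
\label{thm1.1}
Let $E_0<\mu$ and $B\geq0$. There exists $C=C(\Omega,E_0,B)$ with the following property. If $u$ is a solution to \eqref{NLW} on an interval $I$ with $|I|\leq1$, $\vec u(t)\in\scG(E_0)$ for all $t\in I$, and $\norm{h}_{L^1(I;L^2)}\leq B$, then
\begin{align*}
\norm{u}_{S(I)}+\norm{u}_{X(I)}\leq C.
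\end{align*}
\end{theorem}

\begin{remark}
The range $E_0<\mu$ is sharp in the focusing case. Indeed, $(W,0)$ is a limit in $\dot H^1\times L^2(\R^3)$ of $C_0^\infty$ data with $E<\mu$ and $\norm{\nabla\varphi_0}_{L^2}^2<3\mu$. The corresponding solutions on $\R^3$ stay near $W$ for longer and longer times, so their $L^5L^{10}$ norms are unbounded. By scaling and finite speed of propagation, they can be placed in $[0,1]\times\Omega$.
\end{remark}

\begin{remark}
Our proof is by contradiction and gives no explicit value of $C$.
\end{remark}

The first application is to the focusing equation. Let
$K(\varphi):=\norm{\nabla\varphi}_{L^2}^2-\norm{\varphi}_{L^6}^6$
be the Nehari functional.

\begin{theorem}[global existence and decay]
\label{thm1.2}
Let $\iota=-1$, $f(u)=-u^5$, $g=0$, and $\gamma\geq0$. Assume that $(u_0,u_1)\in\cH$ satisfies $E(u_0,u_1)\leq E_0<\mu$ and $K(u_0)\geq0$. Then the solution to \eqref{NLDW} with $\vec u(0)=(u_0,u_1)$ exists on $[0,\infty)$, and $\sup_{t\geq0}\norm{u}_{X([t,t+1])}\leq C$. If $\gamma>0$, then also
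\begin{align*}
\norm{\vec u(t)}_{\cH}\leq Ce^{-ct},\qquad\norm{u}_{S([0,\infty))}\leq C.
\end{align*}
The constants $c,C>0$ depend only on $\Omega$, $\gamma$, and $E_0$.
\end{theorem}

\begin{remark}
The complementary region $E<\mu$, $K<0$ is covered by the known blow-up arguments. See \cite{PaSa75,Oht97} and \cite[Section 5]{Inu19}.
\end{remark}

The second application is to the defocusing equation. Here we assume that
\begin{align}
\label{eq1.4}
f(s)=s^5+f_1(s),\qquad|f_1'(s)|\lesssim1+|s|^q\quad\text{for some }0\leq q<4.
\end{align}

\begin{theorem}
\label{thm1.3}
Assume \eqref{eq1.4} and $\gamma\geq0$. Then all solutions to \eqref{NLDW} are global forward in time and satisfy \eqref{ETS}, where $\Theta$ depends only on $\Omega$, $\gamma$, and $f$.
\end{theorem}

For $g\in L^1_{\mathrm{loc}}(\R;L^2)$, we set $\norm{g}_b:=\sup_t\norm{g}_{L^1(t,t+1;L^2)}$. We denote by $\Sigma$ the closure of $\{g(\cdot+s):s\in\R\}$ in $L^1_{\mathrm{loc}}(\R;L^2)$, and we define
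\begin{align*}
\scA:=\Big\{\vec u(0):u\text{ solves \eqref{NLDW} on $\R$ with a force in }\Sigma,\ \sup_{t\in\R}\norm{\vec u(t)}_{\cH}<\infty\Big\}.
\end{align*}

\begin{theorem}[uniform attractor]
\label{thm1.4}
Assume \eqref{eq1.4}, $\gamma>0$, and that $\Sigma$ is compact. Then $\scA$ is a nonempty compact subset of $\cH$, and
\begin{align*}
\dist_{\cH}(\vec u(t),\scA)\to0\quad\text{as }t\to\infty,
\end{align*}
uniformly over the solutions with a force in $\Sigma$ and with $\vec u(0)$ in a bounded subset of $\cH$. If in addition $\norm{\partial_tg}_b<\infty$, then $\scA$ is bounded in $H^2(\Omega)\times H_0^1(\Omega)$.
\end{theorem}

\begin{remark}
Thus $\scA$ is the uniform attractor in the sense of Chepyzhov and Vishik \cite{ChVi02}. The hull $\Sigma$ is compact for every periodic or almost periodic force, of any size.
\end{remark}

We comment on the proof of Theorem \ref{thm1.1}. We use heat estimates for low frequencies and wave Strichartz estimates for high frequencies (a frequency splitting also appears in \cite{Inu19}). We split at a frequency determined by the length of the time interval, and this produces a concentration at a controlled scale. We then remove the wave radiated from this concentration and lower the energy. This induction on energy goes back to Bourgain \cite{Bou99}, and the use of the Euclidean theory as a black box on short time intervals is in the spirit of Ionescu and Pausader \cite{IoPa12}. The main new ingredient is Proposition \ref{prop2.2}, which shows that the radiated wave does not focus again for a short time, however it meets the boundary. Neither a profile decomposition nor an analysis of glancing rays is needed.

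We fix some notation. We write $A\lesssim B$ if $A\leq CB$, where $C$ may depend on $\Omega$, $\gamma$, and $f$. The inner products of $\cH$ and $L^2$ are $\tbra{\cdot}{\cdot}$ and $(\cdot,\cdot)$. Functions on a domain are extended by zero unless stated otherwise, and we use the symbols $\norm{\cdot}_{\cH}$, $\tbra{\cdot}{\cdot}$, and $E$ also on $\dot H^1(\R^3)\times L^2(\R^3)$. A \emph{free wave} is a finite energy solution of $\partial_t^2w=\Delta w$, with the Dirichlet condition if there is a boundary.

Section \ref{sec2} contains the linear estimates. We prove Theorem \ref{thm1.1} in Section \ref{sec3} and Theorem \ref{thm1.2} in Section \ref{sec4}. Theorems \ref{thm1.3} and \ref{thm1.4} are proved in Section \ref{sec5}.

\section{The linear estimates}
\label{sec2}

\subsection{The Strichartz estimates}

The following estimates are known. The bound in $X(I)$ is proved in \cite{BSS09}, and the damped version is stated in \cite[Section 2]{KSZ16}.

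\begin{proposition}
\label{prop2.1}
Let $w$ solve \eqref{DW} on $I=[t_0,t_1]$. If $|I|\leq1$, then
\begin{align}
\label{eq2.1}
\norm{\vec w}_{L^\infty(I;\cH)}+\norm{w}_{X(I)}+\norm{w}_{S(I)}\lesssim\norm{\vec w(t_0)}_{\cH}+\norm{h}_{L^1(I;L^2)}.
\end{align}
If $\gamma>0$, there exists $c>0$ such that, for intervals of any length,
\begin{align}
\label{eq2.2}
\norm{\vec w(t)}_{\cH}\lesssim e^{-c(t-t_0)}\norm{\vec w(t_0)}_{\cH}+\int_{t_0}^te^{-c(t-s)}\norm{h(s)}_{L^2}ds.
\end{align}
\end{proposition}

The bound in $S(I)$ follows from the H\"older inequality
\begin{align}
\label{eq2.3}
\norm{w}_{S(I)}^5\leq\norm{w}_{X(I)}^4\norm{w}_{L^\infty(I;L^6)},
\end{align}
which we will use several times.

\subsection{Decay of concentrated free waves}

\begin{proposition}[short time $L^6$ decay]
\label{prop2.2}
There exists $t_\Omega\in(0,1]$ with the following property. Let $y\in\Omega$, and let $w$ be a free wave on $\Omega$ such that $\vec w(0)$ is supported in $\{|x-y|\leq r\}$. Then
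\begin{align*}
\norm{w(t)}_{L^6}\lesssim\Big(\frac rt+t^{1/2}\Big)^{2/3}\norm{\vec w(0)}_{\cH}
\qquad\text{for }0<r\leq t\leq t_\Omega.
\end{align*}
The implicit constant does not depend on $y$ or $r$.
\end{proposition}

We reflect across the boundary as in \cite{SmSo07,BSS09} and use the conformal multiplier of Morawetz \cite{Mor62}. The reflected coefficients are only Lipschitz, but this is enough for the multiplier identity. We apply the identity separately to the source and to its mirror image.

\begin{proof}
We may assume that $\norm{\vec w(0)}_{\cH}=1$.

\noindent\textbf{Step 1. Reduction to $\R^3$.}
For $0\leq t\leq t_\Omega$, the function $w(t)$ is supported in $\{|x-y|\leq2t_\Omega\}$. If $\dist(y,\partial\Omega)>2t_\Omega$, then $w$ is a free wave on $\R^3$ for these times, and we set $v=w$.

Otherwise, if $t_\Omega$ is small, the support lies in one of finitely many boundary normal charts. In such a chart $\Omega=\{x_3>0\}$, and the equation reads
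\begin{align}
\label{eq2.4}
b(x)\partial_t^2v=\dive(a(x)\nabla v),
\end{align}
where $b>0$ and the symmetric matrix $a>0$ are smooth, and $a^{13}=a^{23}=0$. We extend $a$ and $b$ to $\{x_3\geq0\}$ with the same properties, constant outside a compact set, and then evenly in $x_3$. The resulting coefficients are Lipschitz on $\R^3$, and \eqref{eq2.4} is invariant under $x\mapsto x^*=(x_1,x_2,-x_3)$.

Let $v$ solve \eqref{eq2.4} on $\R^3$ with the data of $w$ extended by zero. The function $v(t,x)-v(t,x^*)$ solves the Dirichlet problem in $\{x_3>0\}$ with the data of $w$. Hence it equals $w$, and it suffices to estimate $\norm{v(t)}_{L^6(\R^3)}$.

In both cases, after an affine change of variables and division of the equation by a constant, we may assume that $y=0$, $b(0)=1$, and $a(0)=\mathrm{Id}$. All bounds on the coefficients are uniform in $y$. Fix $t\in[r,t_\Omega]$. For $0\leq s\leq t$, we have $\norm{\vec v(s)}_{\cH}\lesssim1$, and on the support of $\vec v(s)$ we have
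\begin{align}
\label{eq2.5}
|x|+|b(x)-1|+|a(x)-\mathrm{Id}|\lesssim t.
\end{align}
In particular, $\norm{v(s)}_{L^2}\lesssim t$ by the Poincar\'e inequality.

\noindent\textbf{Step 2. The conformal energy.}
By mollifying the data, we may assume that $v\in C^k(\R;H^{2-k})$ for $k=0,1,2$. Set
\begin{align*}
e=\tfrac12\left(bv_t^2+a\nabla v\cdot\nabla v\right),\qquad
L=\tfrac12\left(bv_t^2-a\nabla v\cdot\nabla v\right),\qquad
m=bv_t\nabla v.
\end{align*}
From \eqref{eq2.4}, we obtain
\begin{align*}
\partial_te&=\dive(v_t\,a\nabla v),\\
\partial_tm_k&=\dive(\partial_kv\,a\nabla v)+\partial_kL+R_k,\\
\partial_t(bvv_t)&=\dive(v\,a\nabla v)+2L,
\end{align*}
where $R_k=\frac12\left((\partial_ka)\nabla v\cdot\nabla v-(\partial_kb)v_t^2\right)$. We define
\begin{align*}
\cC(s):=\int_{\R^3}\left\{(s^2+|x|^2)e+2s\,x\cdot m+2s\,bvv_t-bv^2\right\}(s,x)\,dx.
\end{align*}
The three identities give
\begin{align*}
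\cC'(s)=\int_{\R^3}\left\{2s(e-L-a\nabla v\cdot\nabla v)+2v_t\,x\cdot(b\,\mathrm{Id}-a)\nabla v+2s\,x\cdot R\right\}dx.
\end{align*}
The first term vanishes. By \eqref{eq2.5}, we get $|\cC'(s)|\lesssim t^2$ for $0\leq s\leq t$. Since $\cC(0)\lesssim r^2$, it follows that $\cC(t)\lesssim r^2+t^3$.

Let $\cC_0$ be the expression $\cC(t)$ with $b$ and $a$ replaced by $1$ and $\mathrm{Id}$. By \eqref{eq2.5}, the replacement costs $O(t^3)$. Therefore
\begin{align*}
\cC_0\lesssim t^2\delta^2,\qquad\delta:=\frac rt+t^{1/2}\leq2.
\end{align*}

\noindent\textbf{Step 3. The $L^6$ norm.}
We work at time $t$. Write $x=\rho\omega$ with $\rho=|x|$, set $\psi=\rho v$, and let $\nabla_\perp$ be the angular part of the gradient. An integration by parts in $\rho$ gives
\begin{align*}
\cC_0&=\frac14\iint\left\{(t+\rho)^2(\psi_t+\psi_\rho)^2+(t-\rho)^2(\psi_t-\psi_\rho)^2\right\}d\rho\,d\omega\\
&\quad+\frac12\int(t^2+\rho^2)|\nabla_\perp v|^2dx.
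\end{align*}
The first integral on the right, with its factor $1/4$, is at least $\frac12\iint(t-\rho)^2\psi_\rho^2\,d\rho\,d\omega$. Moreover, $\int_0^\infty\psi^2d\rho=2\int_0^\infty(t-\rho)\psi\psi_\rho\,d\rho$, so that $\int_0^\infty\psi^2d\rho\leq4\int_0^\infty(t-\rho)^2\psi_\rho^2\,d\rho$. Hence
\begin{align}
\label{eq2.6}
t^{-2}\norm{v}_{L^2}^2+\norm{\nabla_\perp v}_{L^2}^2+\iint_{\rho\leq t/2}\psi_\rho^2\,d\rho\,d\omega\lesssim\delta^2.
\end{align}

Let $\chi$ be a radial cut-off with $\chi=1$ for $\rho\leq t/4$, $\chi=0$ for $\rho\geq t/2$, and $|\nabla\chi|\lesssim1/t$. By the Sobolev inequality and \eqref{eq2.6},
\begin{align*}
\norm{\chi v}_{L^6}^2\lesssim\norm{\nabla(\chi v)}_{L^2}^2=\iint|\partial_\rho(\chi\psi)|^2d\rho\,d\omega+\norm{\chi\nabla_\perp v}_{L^2}^2\lesssim\delta^2.
\end{align*}
The function $(1-\chi)v$ is supported where $t/4\leq\rho\lesssim t$. We decompose it by a fixed partition of unity on the sphere. For each piece $z$, we use the coordinates $(\rho,t\theta_1,t\theta_2)$, where $(\theta_1,\theta_2)$ is a chart on the sphere. In these coordinates $\norm{\partial_1z}_{L^2}\lesssim1$, while $\norm{\partial_2z}_{L^2}+\norm{\partial_3z}_{L^2}\lesssim\delta$ by \eqref{eq2.6}. Rescaling each variable separately in the Sobolev inequality gives
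\begin{align*}
\norm{z}_{L^6}\lesssim\prod_{k=1}^3\norm{\partial_kz}_{L^2}^{1/3}\lesssim\delta^{2/3}.
\end{align*}
Thus $\norm{v(t)}_{L^6}\lesssim\delta+\delta^{2/3}\lesssim\delta^{2/3}$.
\end{proof}

\subsection{Frequency splitting and concentration}

Let $P_r:=e^{r^2\Delta}$ be the Dirichlet heat semigroup. Its kernel is nonnegative and is dominated by the heat kernel of $\R^3$. Hence $P_r$ is a contraction on each $L^p$, and
\begin{align}
\label{eq2.7}
\norm{P_r\varphi}_{L^q}\lesssim r^{-3\left(\frac1p-\frac1q\right)}\norm{\varphi}_{L^p},\qquad1\leq p\leq q\leq\infty.
\end{align}
We need the refined Sobolev inequality of G\'erard, Meyer, and Oru \cite{GMO97}. Its usual proof works on $\Omega$.

\begin{lemma}
\label{lem2.3}
For $\varphi\in H_0^1(\Omega)$, set $N:=\sup_{r>0}r^{1/2}\norm{P_r\varphi}_{L^\infty}$. Then
\begin{align*}
\norm{\varphi}_{L^6}^6\lesssim N^4\norm{\nabla\varphi}_{L^2}^2.
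\end{align*}
\end{lemma}

\begin{proof}
Given $\lambda>0$, take $r=(2N/\lambda)^2$. Then $|P_r\varphi|\leq\lambda/2$, and so $|\{|\varphi|>\lambda\}|\leq4\lambda^{-2}\norm{(1-P_r)\varphi}_{L^2}^2$. Integrating against $\lambda^5d\lambda$, we get
\begin{align*}
\norm{\varphi}_{L^6}^6\lesssim N^4\int_0^\infty\norm{(1-P_r)\varphi}_{L^2}^2\frac{dr}{r^3}.
\end{align*}
By the spectral theorem, the integral is a constant multiple of $\norm{\nabla\varphi}_{L^2}^2$.
\end{proof}

\begin{lemma}[concentration at a controlled scale]
\label{lem2.4}
Let $J$ be a compact interval and let $u\in C(J;H_0^1)$ satisfy
\begin{align*}
\norm{u}_{S(J)}=1,\qquad\norm{\nabla u}_{L^\infty(J;L^2)}+\norm{u}_{X(J)}\leq M.
\end{align*}
Then there exist $t_0\in J$, $x_0\in\Omega$, and $0<r_0\leq C|J|$ such that
\begin{align*}
\norm{u(t_0)}_{L^2(|x-x_0|\leq r_0)}\geq cr_0,
\end{align*}
where $c,C>0$ depend only on $M$.
\end{lemma}

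\begin{proof}
The constants in this proof may depend on $M$. By \eqref{eq2.7}, the low frequency part satisfies $\norm{P_Ru}_{S(J)}\lesssim(|J|/R)^{1/5}$. We choose $R=C|J|$ so that this norm is at most $1/2$. The high frequency part $v:=(1-P_R)u$ then satisfies $\norm{v}_{S(J)}\geq1/2$ and $\norm{v}_{X(J)}\leq2M$. By \eqref{eq2.3}, there exists $t_0\in J$ with $\norm{v(t_0)}_{L^6}\gtrsim1$. Lemma \ref{lem2.3} gives $r>0$ such that
\begin{align*}
1\lesssim r^{1/2}\norm{P_rv(t_0)}_{L^\infty}\lesssim r^{-1}\norm{v(t_0)}_{L^2}\lesssim R/r.
\end{align*}
Here we used \eqref{eq2.7} and $\norm{(1-P_R)\varphi}_{L^2}\leq R\norm{\nabla\varphi}_{L^2}$. Thus $r\lesssim R$.

Since $P_rv=P_ru-P_{r'}u$ with $r'=\sqrt{r^2+R^2}$, there exist $\rho\in\{r,r'\}$ and $x_0\in\Omega$ such that $\rho^{1/2}|P_\rho u(t_0,x_0)|\gtrsim1$. For $\kappa\geq1$, the Gaussian bound on the kernel and the H\"older inequality yield
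\begin{align*}
\rho^{1/2}|P_\rho u(t_0,x_0)|\lesssim\rho^{-1}\norm{u(t_0)}_{L^2(|x-x_0|\leq\kappa\rho)}+e^{-\kappa^2/8}\norm{u(t_0)}_{L^6}.
\end{align*}
We take $\kappa$ large depending on $M$ and set $r_0=\kappa\rho$.
\end{proof}

\section{The energy-to-Strichartz estimate}
\label{sec3}

\subsection{Local theory}

The H\"older inequality gives
\begin{align}
\label{eq3.1}
\norm{f(u)-f(v)}_{L^1(I;L^2)}&\lesssim\left(|I|^{4/5}+\norm{u}_{S(I)}^4+\norm{v}_{S(I)}^4\right)\norm{u-v}_{S(I)},\\
\label{eq3.2}
\norm{f(u)-f(v)}_{L^2}&\lesssim\left(1+\norm{u}_{L^{12}}^4+\norm{v}_{L^{12}}^4\right)\norm{\nabla(u-v)}_{L^2}.
\end{align}
By \eqref{eq2.1}, \eqref{eq3.1}, and a contraction argument in $S(I)$, every datum in $\cH$ generates a unique local solution to \eqref{NLDW}; see \cite{BLP08,KSZ16}. If $\norm{u}_{S([t_0,T))}<\infty$ for a finite $T$, then $f(u)\in L^1(t_0,T;L^2)$. In that case $\vec u$ has a limit in $\cH$ at $T$, and the solution extends beyond $T$. Since $f(u)\in L^1_{\mathrm{loc}}L^2$, solutions satisfy the energy identity.

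When $\iota=-1$, the sharp Sobolev inequality \cite{Tal76} reads
\begin{align}
\label{eq3.3}
\norm{\varphi}_{L^6}^6\leq(3\mu)^{-2}\norm{\nabla\varphi}_{L^2}^6,\qquad\varphi\in\dot H^1(\R^3).
\end{align}
Hence, for either sign and for $\vec\varphi\in\dot H^1\times L^2(\R^3)$,
\begin{align}
\label{eq3.4}
\norm{\nabla\varphi_0}_{L^2}^2<3\mu\quad\Longrightarrow\quad\norm{\vec\varphi}_{\cH}^2\leq3E(\vec\varphi).
\end{align}
Since $3E_0<3\mu$, a continuous curve in $\cH$ which starts in $\scG(E_0)$ remains there as long as its energy is at most $E_0$.

\begin{lemma}[stability]
\label{lem3.1}
For $A\geq0$, there exists $\eps(A)>0$ with the following property. Let $I=[t_0,t_1]$ with $|I|\leq1$. Let $u$ solve \eqref{NLW} on $I$, and let $v$ solve \eqref{NLW} with zero force and $\norm{v}_{S(I)}\leq A$. Let $w$ solve \eqref{DW} with $\gamma=0$, the force $h$, and $\vec w(t_0)=\vec u(t_0)-\vec v(t_0)$. If $\norm{w}_{S(I)}\leq\eps(A)$, then $\norm{u}_{S(I)}\leq A+1$.
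\end{lemma}

\begin{proof}
Set $Z(t):=\norm{u-v}_{S([t_0,t])}$. Divide $I$ into at most $1+(A/\delta)^5$ intervals $[s_{k-1},s_k]$ on which the $S$ norm of $v$ is at most $\delta$. Applying \eqref{eq2.1} to $u-v-w$, we get
\begin{align*}
Z(t)\leq\eps+CA^4Z(s_{k-1})+C\delta^4Z(t)+CZ(t)^5,\qquad t\in[s_{k-1},s_k].
\end{align*}
Fix $\delta$ with $C\delta^4\leq1/4$. As long as $CZ^4\leq1/4$, we have $Z(t)\leq2\eps+2CA^4Z(s_{k-1})$. By induction on $k$ and continuity, $Z(t_1)\leq C(A)\eps\leq1$ if $\eps$ is small.
\end{proof}

\subsection{Solutions on the whole space and on a half space}

We use two known theorems. They concern solutions of $\partial_t^2U-\Delta U+\iota U^5=0$ on $[0,\infty)\times\R^3$ such that
\begin{align}
\label{eq3.5}
\vec U\in C([0,\infty);\dot H^1\times L^2),\quad U\in L^5_{\mathrm{loc}}([0,\infty);L^{10}),\quad\sup_{t\geq0}\|\vec U(t)\|_{\cH}<\infty.
\end{align}

\begin{theorem}[Bahouri--Shatah \cite{BaSh98}, Bahouri--G\'erard \cite{BaGe99}]
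\label{thm3.2}
Let $\iota=1$ and assume \eqref{eq3.5}. Then there exists a free wave $V$ on $\R^3$ such that $\|\vec U(t)-\vec V(t)\|_{\cH}\to0$ as $t\to\infty$.
\end{theorem}

For a nonzero solution $Q\in\dot H^1(\R^3)$ of $-\Delta Q=Q^5$ and $\ell\in\R^3$ with $|\ell|<1$, let $Q_\ell(t,x)$ be the Lorentz transform of $Q$ with velocity $\ell$.

\begin{theorem}[Duyckaerts--Jia--Kenig--Merle \cite{DJKM17}]
\label{thm3.3}
Let $\iota=-1$ and assume \eqref{eq3.5}. Then there exist a free wave $V$ on $\R^3$, times $T_k\to\infty$, an integer $N\geq0$, traveling waves $Q^j_{\ell_j}$, scales $\lambda_k^j>0$, and centers $y_k^j\in\R^3$ such that
\begin{align*}
\vec U(T_k)=\vec V(T_k)+\sum_{j=1}^N\left((\lambda_k^j)^{-\frac12}Q^j_{\ell_j},(\lambda_k^j)^{-\frac32}\partial_tQ^j_{\ell_j}\right)\Big(0,\frac{\cdot-y_k^j}{\lambda_k^j}\Big)+o(1)
\end{align*}
in $\dot H^1\times L^2$, and $\lambda_k^i/\lambda_k^j+\lambda_k^j/\lambda_k^i+|y_k^i-y_k^j|/\lambda_k^j\to\infty$ for $i\neq j$.
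\end{theorem}

Odd reflection of a solution on a half space doubles its energy, so the theorem of \cite{KeMe08} does not apply to the reflected solution. This is why we use Theorem \ref{thm3.3}.

\begin{lemma}
\label{lem3.4}
Assume \eqref{eq3.5}. Suppose that $E(\vec U)<\mu$, or that $U$ is odd with respect to a plane and $E(\vec U)<2\mu$. Then there exist a free wave $V$ on $\R^3$ and $T_k\to\infty$ such that $\|\vec U(T_k)-\vec V(T_k)\|_{\cH}\to0$. If $U$ is odd, then $V$ can be taken odd.
\end{lemma}

\begin{proof}
The last assertion follows by taking the odd part of $V$. By Theorem \ref{thm3.2}, it remains to show that $N=0$ in Theorem \ref{thm3.3}.

As $k\to\infty$, we have $\norm{V(T_k)}_{L^6}\to0$, and any sequence of rescaled translates of $\vec V(T_k)$ tends weakly to zero. These facts follow from the dispersive estimate for data whose Fourier transform is in $C_0^\infty(\R^3\setminus\{0\})$, and then by density. Together with the orthogonality of the parameters, they give
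\begin{align*}
E(\vec U)=\frac12\|\vec V\|_{\cH}^2+\sum_{j=1}^NE(\vec Q^j_{\ell_j}).
\end{align*}
Recall that $E(\vec Q_\ell)=(1-|\ell|^2)^{-1/2}\norm{\nabla Q}_{L^2}^2/3$. Testing the elliptic equation with the positive and negative parts $Q_\pm$, we get $\norm{\nabla Q_\pm}_{L^2}^2=\norm{Q_\pm}_{L^6}^6$. By \eqref{eq3.3}, each nonzero part satisfies $\norm{\nabla Q_\pm}_{L^2}^2\geq3\mu$. Thus $E(\vec Q_\ell)\geq\mu$, and $E(\vec Q_\ell)\geq2\mu$ if $Q$ changes sign.

If $E(\vec U)<\mu$, we conclude that $N=0$. In the odd case, the only other possibility is that $N=1$ and $Q^1$ has one sign, say $Q^1\geq0$. Then the negative part of $U(T_k)$ tends to zero in $L^6$. By oddness, so does the positive part. This contradicts $\norm{U(T_k)}_{L^6}\to\|Q^1_{\ell_1}(0)\|_{L^6}>0$.
\end{proof}

\subsection{Proof of the estimate}

For $E_0<\mu$, let $\Lambda(E_0)$ be the supremum of $\norm{u}_{S(I)}$ over all compact intervals $I$ with $|I|\leq1$ and all solutions to \eqref{NLW} on $I$ with $h=0$ and values in $\scG(E_0)$. We put $\Lambda(E_0)=0$ if $\scG(E_0)$ is empty. The function $\Lambda$ is nondecreasing and vanishes for $E_0\leq0$. If $\Lambda(E_0)<\infty$, then every datum in $\scG(E_0)$ generates a global solution with $h=0$.

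\begin{proposition}
\label{prop3.5}
We have $\Lambda(E_0)<\infty$ for every $E_0<\mu$.
\end{proposition}

\begin{proof}
Suppose that $E_c:=\sup\{E_0<\mu:\Lambda(E_0)<\infty\}$ is less than $\mu$. Take a decreasing sequence $E_n\in(E_c,\mu)$ which tends to $E_c$. There exist solutions $u_n$ with $h=0$ and values in $\scG(E_n)$ on intervals $I_n$ such that $\norm{u_n}_{S(I_n)}\to\infty$. Passing to subintervals, we may also assume that $|I_n|\to0$.

\noindent\textbf{Step 1. Choice of a concentration.}
After shortening $I_n$, we divide it into $N_n\to\infty$ intervals, on each of which the $S$ norm of $u_n$ equals $1$. Let $J_n$ be the shortest of them. By time reversal, we may assume that at least $(N_n-1)/2$ of the intervals lie to the right of $J_n$.

By \eqref{eq3.4} and \eqref{eq2.1}, Lemma \ref{lem2.4} applies on $J_n$ with $M$ independent of $n$. It gives a time in $J_n$, which we translate to $0$, a point $x_n\in\Omega$, and a radius $r_n\leq C|J_n|$. Let $\tau_n$ be the right endpoint of $I_n$. Then
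\begin{align}
\label{eq3.6}
\tau_n\to0,\qquad\tau_n/r_n\to\infty,\qquad\norm{u_n}_{S([0,\tau_n])}\to\infty.
\end{align}
Since $J_n$ is the shortest interval, for each $T>0$ and large $n$ we have
\begin{align}
\label{eq3.7}
\norm{u_n}_{S([0,Tr_n])}^5\leq CT+2.
\end{align}
We set
\begin{align*}
U_n(t,x):=r_n^{1/2}u_n(r_nt,x_n+r_nx),\qquad\Omega_n:=r_n^{-1}(\Omega-x_n).
\end{align*}
This scaling preserves the equation and the norms of $\cH$, $L^6$, and $S$. By Lemma \ref{lem2.4},
\begin{align}
\label{eq3.8}
\norm{U_n(0)}_{L^2(|x|\leq1)}\geq c.
\end{align}

\noindent\textbf{Step 2. The weak limit.}
We pass to subsequences without comment. We may assume that $\dist(x_n,\partial\Omega)/r_n$ has a limit $d\in[0,\infty]$. If $d=\infty$, set $D=\R^3$. Otherwise $x_n$ tends to a boundary point with outer normal $\nu$, and we set $D=\{x\cdot\nu<d\}$. For large $n$, a given compact subset of $D$ lies in $\Omega_n$, and a given compact subset of $\R^3\setminus\overline D$ is disjoint from $\Omega_n$.

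The sequence $\vec U_n$ is bounded in $\dot H^1\times L^2(\R^3)$, uniformly in time. By the equation, $\partial_t^2U_n$ is bounded in $L^\infty_tH^{-1}$ on bounded open sets whose closure lies in $D$. By the Arzel\`a--Ascoli theorem,
\begin{align*}
\vec U_n(t)\rightharpoonup\vec U(t)\quad\text{in }\dot H^1\times L^2(\R^3)\quad\text{for every }t\geq0,
\end{align*}
where $\vec U$ is bounded, weakly continuous, and vanishes outside $D$. By the Rellich theorem, $U_n(t)\to U(t)$ in $L^5_{\mathrm{loc}}$. Thus $U$ solves the equation in $D$, and $U(0)\neq0$ by \eqref{eq3.8}. By \eqref{eq3.7}, we have $U\in L^5(0,T;L^{10})$ for every $T$.

Let $\widetilde U=U$ if $D=\R^3$, and let $\widetilde U$ be the odd extension of $U|_D$ otherwise. Since $U$ has zero trace on $\partial D$, the function $\widetilde U$ solves the equation on $\R^3$. Since $\widetilde U^5\in L^1_{\mathrm{loc}}L^2$, it is given by the Duhamel formula. Hence it satisfies \eqref{eq3.5} and conserves the energy.

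By weak convergence and the Brezis--Lieb lemma \cite{BrLi83}, at time $0$ we have
\begin{align*}
E(\vec U_n)=E(\vec U)+E(\vec U_n-\vec U)+o(1),\qquad\|\vec U_n-\vec U\|_{\cH}^2\leq3E_c+o(1).
\end{align*}
By \eqref{eq3.4}, $E(\vec U_n-\vec U)\geq0$ for large $n$. Therefore $E(\vec U)\leq E_c<\mu$, and Lemma \ref{lem3.4} applies to $\widetilde U$. Restricting to $D$, we obtain a free wave $V$ on $D$ and $T_k\to\infty$ such that
\begin{align}
\label{eq3.9}
\|\vec U(T_k)-\vec V(T_k)\|_{\cH}\to0.
\end{align}
If $V=0$, then $E(\vec U)=0$, and \eqref{eq3.4} gives $\vec U(0)=0$. Hence $V\neq0$.

\noindent\textbf{Step 3. The radiated wave.}
Choose $\vec\varphi\in C_0^\infty(D)^2$ with $\|\vec V(0)-\vec\varphi\|_{\cH}<\|\vec V(0)\|_{\cH}$. Then
\begin{align*}
4\eta:=\langle\vec V(0),\vec\varphi\rangle-\frac12\norm{\vec\varphi}_{\cH}^2>0.
\end{align*}
Let $Y$ and $Y_n$ be the free waves on $D$ and $\Omega_n$ with the data $\vec\varphi$. The latter is defined for large $n$. The compactness argument of Step 2 and uniqueness for the linear problem on $D$ give $\vec Y_n(t)\rightharpoonup\vec Y(t)$ for every $t\geq0$. All these vectors have the norm $\norm{\vec\varphi}_{\cH}$, so the convergence is strong. Since $\langle\vec V,\vec Y\rangle$ is constant in time, \eqref{eq3.9} yields
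\begin{align*}
\lim_{k\to\infty}\lim_{n\to\infty}\langle\vec U_n(T_k),\vec Y_n(T_k)\rangle=\lim_{k\to\infty}\langle\vec U(T_k),\vec Y(T_k)\rangle=\langle\vec V(0),\vec\varphi\rangle.
\end{align*}
Let $w_n$ be the free wave on $\Omega$ obtained from $Y_n$ by undoing the scaling. For $k$ large, and then $n$ large, we get
\begin{align}
\label{eq3.10}
\frac12\norm{\vec u_n(T_kr_n)-\vec w_n(T_kr_n)}_{\cH}^2\leq\frac12\norm{\vec u_n(T_kr_n)}_{\cH}^2-3\eta.
\end{align}

The data of $w_n$ are supported in $\{|x-x_n|\leq Rr_n\}$, where $R$ depends only on $\vec\varphi$. Since $\tau_n\to0$, Proposition \ref{prop2.2} gives, for $T_k\geq R$,
\begin{align}
\label{eq3.11}
\limsup_{n\to\infty}\ \sup_{T_kr_n\leq t\leq\tau_n}\norm{w_n(t)}_{L^6}\lesssim(R/T_k)^{2/3}\norm{\vec\varphi}_{\cH}.
\end{align}

\noindent\textbf{Step 4. Removal of the wave.}
Set $A:=\Lambda(E_c-\eta)<\infty$. Note that $\eta$ and $A$ do not depend on $k$. By \eqref{eq3.11}, \eqref{eq2.1}, and \eqref{eq2.3}, we can fix $k$ so large that, with $s_n:=T_kr_n$ and for all large $n$, we have \eqref{eq3.10} and
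\begin{align*}
\norm{w_n}_{S([s_n,\tau_n])}\leq\eps(A),\qquad\left|\norm{u_n(s_n)-w_n(s_n)}_{L^6}^6-\norm{u_n(s_n)}_{L^6}^6\right|\leq6\eta.
\end{align*}
Then the datum $\vec u_n(s_n)-\vec w_n(s_n)$ has energy at most $E_n-2\eta\leq E_c-\eta$, and the square of its norm is less than $3\mu$. Hence it belongs to $\scG(E_c-\eta)$. It generates a solution $v_n$ with $\norm{v_n}_{S([s_n,\tau_n])}\leq A$. By Lemma \ref{lem3.1},
\begin{align*}
\norm{u_n}_{S([s_n,\tau_n])}\leq A+1.
\end{align*}
Together with \eqref{eq3.7} for $T=T_k$, this bounds $\norm{u_n}_{S([0,\tau_n])}$, which contradicts \eqref{eq3.6}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
We may assume that $I$ is compact. Let $A=\Lambda(E_0)$, and let $C_0$ be the constant in \eqref{eq2.1} for $\gamma=0$. Divide $I$ into at most $1+C_0B/\eps(A)$ intervals $J$ with $C_0\norm{h}_{L^1(J;L^2)}\leq\eps(A)$. On each $J$, compare $u$ with the unforced solution which has the same data at the left endpoint. Lemma \ref{lem3.1} gives $\norm{u}_{S(J)}\leq A+1$. Summing over $J$ bounds $\norm{u}_{S(I)}$, and then \eqref{eq2.1} bounds $\norm{u}_{X(I)}$.
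\end{proof}

\section{Global existence and decay below the ground state}
\label{sec4}

We first record an identity for \eqref{NLDW} with general $f$ and $g$. Let $F$ be a primitive of $f$, let $\beta>0$, and set
\begin{align*}
\Phi(\vec u):=\frac12\norm{\vec u}_{\cH}^2+\beta(u,\partial_tu)+\frac{\beta\gamma}2\norm{u}_{L^2}^2+\int_\Omega F(u)\,dx.
\end{align*}
Multiplying the equation by $\partial_tu+\beta u$, we obtain
\begin{align}
\label{eq4.1}
\frac d{dt}\Phi(\vec u)=-(\gamma-\beta)\norm{\partial_tu}_{L^2}^2-\beta\left(\norm{\nabla u}_{L^2}^2+(f(u),u)\right)+(g,\partial_tu+\beta u).
\end{align}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
Since $K(u_0)\geq0$, we have $\norm{\nabla u_0}_{L^2}^2\leq3E(u_0,u_1)<3\mu$. Thus $(u_0,u_1)\in\scG(E_0)$. The energy does not increase, so $\vec u(t)\in\scG(E_0)$ on the maximal interval of existence. The function $u$ solves \eqref{NLW} with $h=-\gamma\partial_tu$, and $\norm{h(t)}_{L^2}\leq\gamma\sqrt{3E_0}$ by \eqref{eq3.4}. Theorem \ref{thm1.1} bounds the $S$ and $X$ norms on every subinterval of length at most $1$. Hence $u$ is global.

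Let $\gamma>0$ and $F(s)=-s^6/6$. By \eqref{eq3.4} and the Poincar\'e inequality, $\Phi(\vec u)$ is comparable to $\norm{\vec u}_{\cH}^2$ for small $\beta<\gamma$. By \eqref{eq3.3},
\begin{align*}
K(u(t))\geq\left(1-(E_0/\mu)^2\right)\norm{\nabla u(t)}_{L^2}^2.
\end{align*}
Therefore \eqref{eq4.1} gives $\frac d{dt}\Phi\leq-2c\Phi$, and so $\norm{\vec u(t)}_{\cH}\leq Ce^{-ct}$. By \eqref{eq2.3}, we get $\norm{u}_{S([k,k+1])}^5\leq Ce^{-ck}$. We sum this over the integers $k\geq0$.
\end{proof}

\section{The uniform attractor}
\label{sec5}

In this section $\iota=1$ and $f$ satisfies \eqref{eq1.4}. We choose the primitive $F$ so that $F\geq0$. Then
\begin{align}
\label{eq5.1}
sf(s)-F(s)\geq-C,\qquad sf(s)\geq\tfrac12s^6-C.
\end{align}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
Let $u$ be a solution on $I=[t,t']\subset[t,t+1]$, and assume that $\norm{\vec u(t)}_{\cH}+\norm{g}_{L^1(t,t+1;L^2)}\leq M$. The energy identity bounds $\vec u$ in $\cH$ on $I$ in terms of $M$. Thus $\vec u$ takes values in $\scG(E_0)$ and $\norm{g-\gamma\partial_tu}_{L^1(I;L^2)}\leq B$, where $E_0$ and $B$ depend only on $M$.

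Let $C_1=C(\Omega,E_0,B+1)$ be the constant of Theorem \ref{thm1.1}. For every $\delta>0$ and $J\subset I$, \eqref{eq1.4} gives
\begin{align*}
\norm{f_1(u)}_{L^1(J;L^2)}\leq\delta\norm{u}_{S(J)}^5+C_\delta|J|.
\end{align*}
Choose $\delta$ with $\delta(C_1+1)^5\leq1/2$, and let $C_\delta|J|\leq1/2$. If $\norm{u}_{S(J)}\leq C_1+1$, then Theorem \ref{thm1.1} applies with $h=g-\gamma\partial_tu-f_1(u)$ and gives $\norm{u}_{S(J)}+\norm{u}_{X(J)}\leq C_1$. By continuity in the right endpoint of $J$, the last bound holds for every such $J$. Summing over a partition of $I$, we obtain global existence and \eqref{ETS}.
\end{proof}

For compactness we use the energy method of Ball \cite{Bal04}, as in \cite{KSZ16,SaZe20}. The role of \eqref{ETS} is to ensure that weak limits of solutions satisfy the energy identity. The proof of regularity follows an idea of Hale and Raugel \cite{HaRa03}.

\begin{proof}[Proof of Theorem \ref{thm1.4}]
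\textbf{Step 1. Dissipation.}
The set $\Sigma$ is invariant under translations, and $\norm{\sigma}_b\leq\norm{g}_b<\infty$ for $\sigma\in\Sigma$. For a solution with the force $\sigma$, we rewrite \eqref{eq4.1} as
\begin{align}
\label{eq5.2}
\frac d{dt}\Phi(\vec u)+\beta\Phi(\vec u)+\Psi(\vec u)=(\sigma,\partial_tu+\beta u),
\end{align}
where
\begin{align*}
\Psi(\vec u)&:=\Big(\gamma-\frac{3\beta}2\Big)\norm{\partial_tu}_{L^2}^2+\frac\beta2\norm{\nabla u}_{L^2}^2-\beta^2(u,\partial_tu)-\frac{\beta^2\gamma}2\norm{u}_{L^2}^2\\
&\quad+\beta\int_\Omega(uf(u)-F(u))\,dx.
\end{align*}
Fix $\beta$ so small that the quadratic parts of $\Phi$ and $\Psi$ are equivalent to $\norm{\cdot}_{\cH}^2$. By \eqref{eq5.1} and the Fatou lemma, $\Phi$ and $\Psi$ are weakly sequentially lower semicontinuous on $\cH$, and $\Psi\geq-C$. The function $y=(1+\Phi(\vec u))^{1/2}$ satisfies $y'+\beta y/2\lesssim1+\norm{\sigma}_{L^2}$. Hence
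\begin{align}
\label{eq5.3}
\norm{\vec u(t)}_{\cH}\lesssim e^{-\beta(t-s)/2}y(s)+1+\norm{g}_b,\qquad t\geq s.
\end{align}
In particular, all bounded solutions on $\R$ obey a common bound.

\noindent\textbf{Step 2. Compactness.}
Let $u_n$ be solutions on $[-T_n,\infty)$ with forces $\sigma_n\in\Sigma$, where $T_n\to\infty$ and $\vec u_n(-T_n)$ is bounded. We claim that a subsequence of $\vec u_n(0)$ converges in $\cH$ to a point of $\scA$.

By \eqref{eq5.3} and the Arzel\`a--Ascoli theorem, we may assume that $\sigma_n\to\sigma$ in $\Sigma$ and $\vec u_n(t)\rightharpoonup\vec u(t)$ in $\cH$ for every $t\in\R$. The limit is bounded in $\cH$ and solves the equation with the force $\sigma$ in the sense of distributions. By \eqref{ETS} and \eqref{eq2.3}, we have $u\in S(J)$ for every compact $J$. Thus $f(u)\in L^1_{\mathrm{loc}}L^2$, so $u$ is a solution and satisfies \eqref{eq5.2}. In particular, $\vec u(0)\in\scA$.

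For $T>0$, integration of \eqref{eq5.2} gives
\begin{align*}
\Phi(\vec u_n(0))=e^{-\beta T}\Phi(\vec u_n(-T))+\int_{-T}^0e^{\beta t}\left\{(\sigma_n,\partial_tu_n+\beta u_n)-\Psi(\vec u_n)\right\}dt.
\end{align*}
The term with $\sigma_n$ converges, because $\sigma_n\to\sigma$ strongly in $L^1(-T,0;L^2)$. By the Fatou lemma and the same identity for $u$, we get
\begin{align*}
\limsup_{n\to\infty}\Phi(\vec u_n(0))\leq\Phi(\vec u(0))+Ce^{-\beta T}.
\end{align*}
Let $T\to\infty$. The quadratic part and the potential part of $\Phi$ are each weakly lower semicontinuous, so each of them converges. Hence $\vec u_n(0)\to\vec u(0)$ in $\cH$.

The claim shows that $\scA$ is nonempty and attracts uniformly. Applied to bounded solutions on $\R$, it shows that $\scA$ is compact.

\noindent\textbf{Step 3. Regularity.}
Assume that $\norm{\partial_tg}_b<\infty$. Then $\norm{\sigma}_{L^\infty L^2}\leq C$ and $\norm{\sigma(\cdot+\tau)-\sigma}_b\leq C\tau$ for $\sigma\in\Sigma$ and $\tau>0$.

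By \eqref{ETS}, \eqref{eq3.2}, the Gronwall inequality, and \eqref{eq2.1}, the map $(\vec u(0),\sigma)\mapsto u$ is continuous from $\scA\times\Sigma$ to $X([0,1])$. Its image is therefore compact. Hence, for every $\delta>0$, there exists $\lambda$ such that all bounded solutions $u$ on $\R$ satisfy
\begin{align}
\label{eq5.4}
\sup_{t\in\R}\norm{(|u|-\lambda)_+}_{X([t,t+1])}^4\leq\delta.
\end{align}

For such a solution, set $z(t)=\tau^{-1}(u(t+\tau)-u(t))$. Then $\vec z$ is bounded in $\cH$ for fixed $\tau$, and $\norm{z(t)}_{L^2}\leq C$ uniformly in $\tau$. It solves \eqref{DW} with
\begin{align*}
h=\tau^{-1}(\sigma(\cdot+\tau)-\sigma)-pz,\qquad|p(t)|\lesssim1+u(t)^4+u(t+\tau)^4.
\end{align*}
By \eqref{eq5.4} and the H\"older inequality, $\norm{h}_b\leq C(\lambda)+C\delta\norm{\vec z}_{L^\infty(\R;\cH)}$. Letting $t_0\to-\infty$ in \eqref{eq2.2}, we get $\norm{\vec z}_{L^\infty(\R;\cH)}\lesssim\norm{h}_b$. Taking $\delta$ small, we obtain a bound on $\vec z$ which is independent of $\tau$ and $u$.

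Thus $\vec u$ is uniformly Lipschitz in $\cH$. It follows that $\partial_tu(t)$ is bounded in $H_0^1$ and that $G(t):=-\Delta u(t)+f(u(t))$ is bounded in $L^2$. These bounds hold for almost every $t$, and then for every $t$ by weak continuity. We test the last equation with $u\,m^4$, where $m=\min\{|u|,n\}$. The gradient term is nonnegative, so \eqref{eq5.1} gives
\begin{align*}
\frac12\int_\Omega u^6m^4\,dx\leq C\norm{u}_{L^4}^4+\norm{G}_{L^2}\Big(\int_\Omega u^6m^4\,dx\Big)^{1/2}.
\end{align*}
Letting $n\to\infty$, we bound $u(t)$ in $L^{10}$, and hence $\Delta u(t)$ in $L^2$. Elliptic regularity gives the bound in $H^2$.
\end{proof}

\end{document}
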